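# Minimal surfaces of every possible topological type in every hyperkähler K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary hyperkähler metric on the K3 manifold, we determine which genera, homology classes and degrees of the Gauss lift are realised by non-holomorphic immersed minimal surfaces. The only restriction is that the Gauss lift must be a branched covering of the sphere, and every admissible type occurs infinitely often. In particular, every map from the 2-sphere to a Ricci-flat K3 surface is homotopic to a minimal immersion with degree-1 Gauss lift. The surfaces are obtained by gluing small minimal surfaces of $\mathbb R^4$ to long cylinders that wind around the fibres of many different elliptic fibrations. No symmetry, genericity or degeneration of the metric is assumed.

## 1. Introduction

A hyperkähler metric on the K3 manifold $X$ is Kähler for a 2-sphere $\mathbb S$ of complex structures, and a curve that is holomorphic for one of them minimises area. Such curves are topologically very constrained: an irreducible one has self-intersection at least $-2$. The study of the remaining minimal surfaces goes back to Yau's question on stable minimal spheres in Ricci-flat Kähler manifolds [Ya, Question 64]. Micallef–Wolfson [MW] found non-holomorphic area minimisers for metrics near an orbifold limit. Foscolo [Fo] and Zhu [Zh] found non-holomorphic stable spheres for metrics near a collapsed limit. For a general metric, the theorem of Sacks–Uhlenbeck [SU] gives minimal spheres that generate $\pi_2(X)=H_2(X;\mathbb Z)$. Because of bubbling, it does not give one in a prescribed class.

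An immersion $u:\Sigma\to X$ of a closed connected oriented surface has three topological invariants. They are the genus $\gamma$, the homology class $\alpha$, and the degree $d$ of the Gauss lift $a:\Sigma\to\mathbb S$, which records the complex structure for which the tangent plane is a complex line. The degree determines the normal Euler number through Webster's formula $e(N\Sigma)=2\gamma-2-2d$ [We]. By Eells–Salamon [ES], $u$ is minimal exactly when $a$ is holomorphic. A non-holomorphic minimal surface therefore has $d\geq1$, and $d=1$ forces $\gamma=0$.

Spheres with $d=1$ are of special interest, since they are the links of singularities of Fueter and triholomorphic maps [Wa, BT, Es]. Foscolo–Trinca [FT] constructed unstable ones, in classes of square $-4$, for certain highly symmetric and nearly collapsed metrics on $X$. They concluded that topological data cannot characterise stability. In this paper we determine which topological data occur at all, for every metric.

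**Theorem.** *Let $g$ be any hyperkähler metric on the K3 manifold $X$. Let $\alpha\in H_2(X;\mathbb Z)$, and let $\gamma\geq 0$ and $d$ be integers. There is a non-holomorphic minimal immersion of the closed connected oriented surface of genus $\gamma$, representing $\alpha$ and with Gauss lift of degree $d$, if and only if*
$$d\geq2\qquad\text{or}\qquad(\gamma,d)=(0,1).$$
*In that case the number of unstable such immersions of area at most $L$, up to reparametrisation, grows faster than every power of $L$.*

The case of spheres solves the existence problem for harmonic maps $S^2\to X$.

**Corollary.** *For every hyperkähler metric on $X$, every homotopy class of maps $S^2\to X$ contains a harmonic map. In fact it contains minimal immersions with degree-1 Gauss lift and arbitrarily large area.*

*Remark.* By Smale–Hirsch theory [Hi], $(\gamma,\alpha,d)$ determines the regular homotopy class. The theorem thus identifies all regular homotopy classes that contain a non-holomorphic minimal immersion. It makes no assertion about embeddedness, which would force $\alpha^2=2\gamma-2-2d$, or about which types have stable representatives.

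In the gluing constructions cited above, the small parameter comes from a degeneration of the metric. Here the metric is fixed and the small parameter is the inverse of the area. We use two building blocks.

A *string* is a long, nearly holomorphic sphere. It starts on a nodal fibre of an elliptic fibration, winds a large number of times around the fibres while drifting along straight segments in the base, and ends on a nodal fibre. A *core* is a small copy of a complete minimal surface in $\mathbb R^4$ with degree-1 Gauss lift and catenoidal ends.

Strings attached to the ends of a core pull on it like springs, and we show that non-degenerate equilibria give minimal surfaces (Theorem 4.4). One more turn of a string adds the fibre class to the homology class, and changes neither $\gamma$ nor $d$. It remains to find fibrations whose classes generate $H_2(X;\mathbb Z)$ and whose strings reach a common point. This is done in Section 2. Sections 3 and 4 contain the gluing construction, and Section 5 deduces the theorem.

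Several ideas are borrowed. Balancing conditions and the opening of nodes come from Kapouleas [Ka] and Traizet [Tr]. The cores are sums of catenoids in the spirit of Rosenberg–Toubiana [RT], and the splitting of the gluing equation is similar to that in [HT]. The relation between holomorphic discs in elliptic K3 surfaces and straight rays in the base was studied by Lin [Li]. Surfaces lying over segments also appear in Gibbons–Hawking spaces [LO, FT] and in collapsing K3 surfaces [PT]. The elliptic fibrations in a generic twistor family were counted by Filip [Fi].

## 2. The ambient space

This section fixes conventions and produces the elliptic fibrations that we need. Standard facts about K3 surfaces can be found in [Hu].

### 2.1. Minimal surfaces

Regard $\mathbb S$ as the unit sphere of imaginary quaternions, and give it the complex structure $jv=-Jv$ on $T_J\mathbb S$. The Gauss lift of a conformal immersion is defined by
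$$du\circ j=a\,du. \tag{2.1}$$
This differs from the convention of [FT] by the antipodal map and by the orientation of $\mathbb S$, so the degrees agree.

If $a$ is holomorphic, every solution of (2.1) is weakly conformal and harmonic. Indeed $d^\nabla(du\circ j)=da\wedge du$, and $da\wedge du=(da\circ j)\wedge(du\circ j)=-da\wedge du$.

Write $\omega_J=g(J\cdot,\cdot)$. Given $I\in\mathbb S$, choose $\kappa\in\mathbb S$ orthogonal to $I$, and put $\omega=\omega_I$ and $\Omega=\omega_\kappa+\mathrm i\omega_{I\kappa}$. Complex numbers act on tangent vectors through $I$, so $\kappa$ is antilinear. In a unitary coframe with $\Omega=dx\wedge dy$, let $J_h$ have $(1,0)$-forms $dx-\bar h\,d\bar y$ and $dy+\bar h\,d\bar x$. Then $h$ is a holomorphic coordinate on $\mathbb S\setminus\{-I\}$, and
$$J_h=I+2\mathrm i\bar h\kappa+O(|h|^2). \tag{2.2}$$
For $a=J_h$, equation (2.1) becomes
$$\bar\partial u+\bar h\,\kappa\,\partial u=0, \tag{2.3}$$
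where $\partial$ and $\bar\partial$ refer to $I$. The wedge product of the two $(1,0)$-forms pulls back to zero, so
$$u^*\Omega=2\mathrm i\bar h\,u^*\omega-\bar h^2u^*\bar\Omega. \tag{2.4}$$
The pair $(-I,\kappa)$ has 2-form $\bar\Omega$ and coordinate $-1/h$.

### 2.2. Tate domains

The Tate curve is the elliptic fibration over the unit disc with fibre $\mathbb C^*/q^{\mathbb Z}$ over $q\ne0$ and a nodal fibre over $0$.

Let $\pi$ be an elliptic fibration of a K3 surface with holomorphic 2-form $\Omega$; we do not require a section. Suppose that over a disc $D$ in the base, $\pi$ is the pull-back of the Tate curve by a holomorphic function $q$ with simple zeros. There is then a local biholomorphism over $D$,
$$\Psi:\{(x,y,b)\in\mathbb C^2\times D: xy=q(b)\}\longrightarrow\pi^{-1}(D),\qquad \Psi(x,y,b)=\Psi(1/y,xy^2,b). \tag{2.5}$$
For $t=q(b)$, the set
$$N_t=\{(z,w): zw=t,\ |z|\leq1,\ |w|\leq1\}$$
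is a fundamental domain for the fibre over $b$. Since the fibres are compact,
$$\Psi^*\Omega=\frac{dx}{x}\wedge dZ \tag{2.6}$$
for a holomorphic function $Z$ on $D$ without critical points. If $Z$ is injective, we call $D$ a *Tate domain* and identify it with $Z(D)\subset\mathbb C$.

We call $\pi$ *$\delta$-good* if it has a Tate domain $D$ with $|q|<\delta$, containing a closed triangle $T$ whose vertices are zeros of $q$, such that $\pi^{-1}(T)$ carries more than a fraction $1-\delta$ of the total volume $\int\Omega\wedge\bar\Omega$. Conjugating $x,y,Z$ shows that $\pi$ is then also $\delta$-good for the opposite complex structure.

Identify $\Lambda=H_2(X;\mathbb Z)$ with $H^2(X;\mathbb Z)$. For a primitive isotropic $f\in\Lambda$, the lattice $f^\perp/f$ is isometric to the even unimodular lattice $\Lambda_0$ of signature $(2,18)$. If $[\Omega]\cdot f=0$, the *period* of $f$ is the image in $(f^\perp/f)\otimes\mathbb R$ of the plane spanned by $\operatorname{Re}[\Omega]$ and $\operatorname{Im}[\Omega]$. After a choice of isometry, it is a point of the Grassmannian $\mathrm{Gr}$ of positive 2-planes in $\Lambda_0\otimes\mathbb R$.

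**Lemma 2.1.** *For every $\delta\in(0,1)$ there is a non-empty open set $\mathcal O\subset\mathrm{Gr}$ consisting of periods of $\delta$-good fibrations.*

*Proof.* We use Sen's degeneration [Se]. In this proof $x,y$ are Weierstrass coordinates and $s$ is a local coordinate on $\mathbb P^1$. For small $t>0$ consider
$$y^2=F:=x^3+a_2x^2+ta_4x+t^2a_6,\qquad a_k\in H^0(\mathbb P^1,\mathcal O(2k)),\qquad\Omega=\frac{dx}{y}\wedge ds.$$
Choose $a_2$ with four simple zeros, and $a_4$ not vanishing at any of them.

The integral $\int ds/\sqrt{a_2}$ identifies $\mathbb P^1$ with $(\mathbb C/\Gamma)/\pm1$ for a lattice $\Gamma$. The open triangle spanned by $0$ and a basis of $\Gamma$ embeds in $\mathbb P^1$ with full measure, and it avoids the zeros of $a_2$. Inside it choose a closed triangle $T'$ with more than a fraction $1-\delta$ of the flat area, and a relatively compact disc $D\supset T'$.

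Choose $a_6$ so that $\Delta=a_4^2-4a_2a_6$ has simple zeros at the vertices of $T'$. By Bertini's theorem, after a small change of $a_6$ and $T'$, all zeros of $\Delta$ are simple. The discriminant of $F$ is
$$t^2\big(a_2^2\Delta-4ta_4^3+18ta_2a_4a_6-27t^2a_6^2\big).$$
It has one simple zero near each zero of $\Delta$ and two near each zero of $a_2$. We therefore have a K3 surface with 24 nodal fibres.

Over $\bar D$, two roots of $F$ are $O(t)$ and the third is near $-a_2$. A small fixed circle $|x|=r$ lifts to a primitive cycle in each fibre, which is the vanishing cycle at every singular fibre over $D$. Normalise its period to be $1$. The second period $\tau$ is then defined modulo $\mathbb Z$, and $q=e^{2\pi\mathrm i\tau}$ is holomorphic on $D$ with simple zeros at the singular fibres. Since there is a section, the fibration over $D$ is the pull-back of the Tate curve by $q$ [Ko].

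As $t\to0$ we have $q\to0$ and $dZ\to\pm ds/\sqrt{a_2}$, uniformly near $\bar D$. Hence $D$ is a Tate domain, and three zeros of $q$ span a triangle $T$ converging to $T'$.

The volume form is a constant multiple of $|dx|^2|ds|^2/|F|$. Work over a coordinate disc in the base, with $r$ small and $C$ large, and split the integral into three regions.

- The region $|x|\geq r$ contributes $O(1)$.
- The region $|x|\leq Ct$ also contributes $O(1)$. To see this, substitute $x=tx'$ and note that the curve $a_2x'^2+a_4x'+a_6=0$ is smooth.
- In between, $F/x^2=a_2+O(r+C^{-1})$ as a holomorphic function of $s$, and $\int|dx|^2/|x|^2=2\pi\log(1/t)+O(1)$.

Let $t\to0$, and then $r\to0$ and $C\to\infty$. It follows that the push-forward of the normalised volume converges weakly to the normalised flat measure $|ds|^2/|a_2|$. So the fibration is $\delta$-good for small $t$.

Fix such a $t$. All the properties used persist under small changes of the Weierstrass coefficients. By the local Torelli theorem, the resulting periods fill an open set. ∎

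### 2.3. Good fibrations for a fixed metric

Now fix $g$. Let $H^+\subset\Lambda\otimes\mathbb R$ be the positive 3-plane spanned by the classes $[\omega_J]$, and let $x^+$ denote the projection of $x$ to $H^+$. A primitive isotropic $f$ determines the $I_f\in\mathbb S$ for which $[\omega_{I_f}]$ is a positive multiple of $f^+$. For $I_f$, the class $f$ has type $(1,1)$ and lies on the boundary of the positive cone, and its period is the image of $H^+\cap f^\perp$. It is nef if and only if it pairs non-negatively with every $(-2)$-curve of $(X,I_f)$.

**Lemma 2.2.** *If $f$ is nef for $I_f$ and its period lies in $\mathcal O$, then $(X,I_f)$ has a $\delta$-good fibration with fibre class $f$.*

*Proof.* Let $(Y,\Omega_Y,\pi)$ be $\delta$-good with the same period and fibre class $f_Y$. After rescaling $\Omega_Y$, and conjugating $Y$ if necessary, there is an isometry $\phi:H^2(Y;\mathbb Z)\to\Lambda$ with $\phi(f_Y)=f$ and $\phi([\Omega_Y]+cf_Y)=[\Omega]$ for some $c\in\mathbb C$.

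Let $\eta$ be an area form of total area one on the base. Consider the degenerate twistor deformation $\Omega'=\Omega_Y+c\pi^*\eta$ [Ve]. Over any disc write $\eta=d\beta$ with $\beta$ of type $(1,0)$. The real vector field $v$ defined by $\iota_v\Omega_Y=c\pi^*\beta$ is vertical, and its time-one flow pulls $\Omega_Y$ back to $\Omega'$. So $\Omega'$ defines a K3 surface $Y'$ on which $\pi$ is holomorphic, and which is isomorphic to $Y$ over every disc. Its volume form is unchanged, so $Y'$ is $\delta$-good.

The map $\phi$ is a Hodge isometry from $Y'$ to $(X,I_f)$ that preserves positive cones. By the global Torelli theorem, $w\phi$ is induced by an isomorphism for some $w$ in the Weyl group. Both $f$ and $wf$ are nef, and a Weyl orbit meets the nef cone at most once. Hence $wf=f$. ∎

**Proposition 2.3.** *For every $\delta\in(0,1)$ and $M\geq22$ there are $I_0,\dots,I_M\in\mathbb S$ and $\delta$-good fibrations of $(X,I_j)$, with fibre classes $f_j$, such that the points $\pm I_j$ are all distinct and $f_1,\dots,f_{22}$ is a basis of $\Lambda$.*

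*Proof.* For a primitive isotropic $e$ and $v\in e^\perp\cap\Lambda$, the Eichler transvection
$$E_v(x)=x+(x\cdot e)v-(x\cdot v)e-\tfrac12v^2(x\cdot e)e$$
is an isometry of $\Lambda$ with inverse $E_{-v}$. If $v^2\neq0$, let $r_v$ be the reflection in $v$.

*Step 1: periods.* Let $f$ be isotropic with $f\cdot e=1$. Identify both $e^\perp/e$ and $f^\perp/f$ with $\langle e,f\rangle^\perp$. We claim that the period of $E_{nv}f$, transported by $E_{-nv}$, converges as $n\to\infty$ to $r_v$ applied to the period of $e$.

The transported period is the image of $E_{-nv}(H^+)\cap f^\perp$. Take $x\in H^+$ with $x\cdot e=1$, and take $y\in H^+\cap e^\perp$. Then
$$n^{-2}E_{-nv}x\to-\tfrac12v^2e,\qquad E_{-nv}\Big(y+\frac{2\,y\cdot v}{nv^2}\,x\Big)\to r_v(y)+\text{const}\cdot e.$$
So $E_{-nv}H^+$ converges to $\mathbb Re+r_v(H^+\cap e^\perp)$. This limit is transverse to $f^\perp$, which proves the claim.

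Consider the closure in $\mathrm{Gr}$ of the set of all periods of primitive isotropic vectors, under all choices of isometry. By the claim it is invariant under all rational reflections, hence under $O(2,18)$. It is therefore all of $\mathrm{Gr}$. Consequently we can fix $e$ such that
$$r_v(\text{period of }e)\in\mathcal O \tag{2.7}$$
for all $v$ in a non-empty open cone of $e^\perp\otimes\mathbb R$.

*Step 2: choice of vectors.* Take $f$ as in Step 1, and a basis $w_1,\dots,w_{20}$ of $\langle e,f\rangle^\perp$ with $w_1\cdot w_2=1$. The vectors $f$, $E_{w_i}f$ and $E_{w_1+w_2}f$ form a basis of $\Lambda$. Thus there are distinct isotropic vectors $f^0,\dots,f^M$ with $f^j\cdot e=1$, such that $f^1,\dots,f^{22}$ is a basis.

Apply $E_{mw}$ to all of them, with $m$ large and $w^+\notin\mathbb Re^+$. We may then assume that $(f^j)^+\notin\mathbb Re^+$ for every $j$. Avoiding finitely many hyperplanes, choose an integral $v$ satisfying (2.7) such that
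$$(f^j)^+,\ v^+,\ e^+\ \text{ is a basis of }H^+,\qquad (f^i-f^j)\cdot v\ne0\quad(i\neq j). \tag{2.8}$$
We show that $f_j=E_{nv}f^j$ has the required properties for large $n$. By Step 1 the periods lie in $\mathcal O$.

*Step 3: nefness.* Fix $j$ and write $f(n)=E_{nv}f^j$. Suppose that for infinitely many $n$ there is a $(-2)$-curve of $I_{f(n)}$ whose class $c_n$ satisfies $c_n\cdot f(n)\leq-1$. Write $c_n=m_nf(n)+k_n$ with $m_n>0$ and $k_n\perp H^+$. Then
$$0>k_n^2=-2-2m_n\,c_n\cdot f(n)\geq-2+2m_n. \tag{2.9}$$
So $0<m_n<1$ and $k_n$ is bounded.

The rational subspace $Q=\operatorname{span}(f^j,v,e)$ contains $f(n)$, and by (2.8) it meets $(H^+)^\perp$ trivially. The image of $\Lambda$ modulo $Q$ is discrete, so $k_n$ takes finitely many values. Pass to a subsequence with $k_n=k$. Since $m_n+k\cdot e=c_n\cdot e$ is an integer, $m_n=m$ is also constant.

By (2.9), $k\cdot f(n)=c_n\cdot f(n)$ is now constant along the subsequence. It is a polynomial in $n$ with quadratic coefficient $-\frac12v^2\,k\cdot e$. Hence $k\cdot e=0$, and $m$ is an integer. This contradicts $0<m<1$. So $f_j$ is nef for large $n$, and Lemma 2.2 applies.

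*Step 4: distinctness.* Suppose $(E_{nv}f^i)^+=m_n(E_{nv}f^j)^+$ for infinitely many $n$, and compare coordinates in the basis (2.8). The first coordinate shows that $m_n$ is constant. The second shows that $m_n=1$. The third gives $(f^i-f^j)\cdot v=0$, so $i=j$. ∎

## 3. Approximate minimal surfaces

We now describe the building blocks and the Riemann surface obtained by joining them. Throughout, $\chi$ is a radial cut-off function on $\mathbb C$, equal to $1$ near $0$ and with small fixed support.

### 3.1. Flat models

Identify a tangent space of $X$ with $\mathbb R^4$, on which $\mathbb S$ acts. Let $J$ denote the tautological function on $\mathbb S$. For an $\mathbb R^4$-valued 1-form $\vartheta$ and function $\eta$ on $\mathbb S$, put
$$\vartheta^{0,1}=\tfrac12(\vartheta+J\vartheta\circ j),\qquad\mathcal D\eta=(d\eta)^{0,1},\qquad\mathcal F(\vartheta)=\int_{\mathbb S}dJ\wedge\vartheta\in\mathbb R^4.$$
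Thus $\mathcal D\eta=0$ is equation (2.1) in flat space with $a=\mathrm{id}$. Since $dJ\circ j=-J\,dJ=dJ\,J$, we have $dJ\wedge\vartheta^{0,1}=dJ\wedge\vartheta$.

**Lemma 3.1.** *For $1<p<\infty$, the kernel of $\mathcal D:W^{1,p}\to L^p$ consists of the constants. Its image consists of the $(0,1)$-forms annihilated by $\mathcal F$, and $\mathcal F$ is onto.*

*Proof.* Elements of the kernel are harmonic, hence constant. The operator is a real Cauchy–Riemann operator on a bundle of complex rank 2 and degree $-2$ over a sphere, so its index is $0$. By Stokes' theorem $\mathcal F\circ\mathcal D=0$. Finally, $\mathcal F(dJ\,Jv)=\pm8\pi v$. ∎

In a coordinate $h$ as in §2.1, formula (2.2) gives
$$\oint_{|h|=r}dJ\cdot\frac vh=4\pi\kappa v+O(r|v|). \tag{3.1}$$
By Stokes' theorem, the integral of $dJ\wedge\mathcal D\eta$ over the complement of some coordinate discs is the sum of the anticlockwise integrals $\oint dJ\cdot\eta$ around them.

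For $v\ne0$, the catenoid
$$C_v(h)=(h^{-1}+\bar h)\,v+\log|h|^2\,\kappa v$$
is an immersed solution of (2.3) on $\mathbb S\setminus\{\pm I\}$. Its tangent plane at $h$ meets $\mathbb Cv$ exactly in the real line $\mathbb R\,\mathrm i\bar hv$.

Take finitely many distinct points $I_s\in\mathbb S$, with associated $\kappa_s$ and $h_s$. Take vectors $v_s$ that are *balanced*, meaning that $\sum\kappa_sv_s=0$. The form $\mathcal D\sum\chi(h_s)C_{v_s}(h_s)$ extends smoothly to $\mathbb S$, and by (3.1) it is annihilated by $\mathcal F$. So there is a smooth function $\eta$, depending linearly on $(v_s)$, such that
$$\Xi_\infty=\sum_s\chi(h_s)C_{v_s}(h_s)+\eta$$
solves $\mathcal D\Xi_\infty=0$ away from the $I_s$. We call $\Xi_\infty$ the *flat model* of $(v_s)$.

Up to constants, it is the only solution that differs from $\sum\chi(h_s)v_s/h_s$ by a function in $W^{1,3/2}(\mathbb S)$. For example, the vectors $v,-v$ at $(I,\kappa),(-I,\kappa)$ have flat model $C_v$.

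**Lemma 3.2.** *Let $v\neq0$. At finitely many points $I_s\ne\pm I$, fix $I_s$-complex lines $L_s$ different from the tangent plane of $C_v$ at $I_s$. Consider a balanced collection whose vectors at $\pm I$ are sufficiently close to $\pm v$. Suppose each remaining $v_s$ is non-zero, is sufficiently small, and makes a sufficiently small angle with $L_s$. Then the flat model is an immersion.*

*Proof.* The derivative $\partial\Xi_\infty/\partial h$ is meromorphic with values in $\mathbb R^4\otimes\mathbb C$, and we must show that it has no zero. On a fixed small disc about $I_s$ it has the form
$$A(h_s)+|v_s|\,h_s^{-2}B(h_s).$$
Here $A$ is close to the derivative of $C_v$ at $I_s$, and $B$ is close to a vector of fixed non-zero length in $L_s^{1,0}$. By hypothesis these are linearly independent, so the sum does not vanish.

Near $\pm I$ the double poles dominate. On the remaining compact set, $d\Xi_\infty$ is close to $dC_v$. ∎

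### 3.2. Configurations

Let $\delta_0\leq\frac14$ be the universal constant of Lemma 4.1 below. A *configuration* consists of $d$ *cores*, labelled $\nu=1,\dots,d$, and finitely many *strings*. A string $s$ carries the following data:

- a pair $(I_s,\kappa_s)$, and an elliptic fibration of $(X,I_s)$ with fibre class $f_s$ and fibre area $A_s$;
- a Tate domain $D_s$ with $|q|<\delta_0$;
- a list of $m=m_s\in\{1,2\}$ distinct cores $\nu(s,1),\dots,\nu(s,m)$ to which it is attached;
- two zeros $Z_{s,0},Z_{s,m+1}$ of $q$, possibly equal, called its *anchors*;
- positive weights $\lambda_{s,0},\dots,\lambda_{s,m}$.

Given positions $p=(p_1,\dots,p_d)\in X^d$ lying over the relevant Tate domains, let $Z_{s,i}\in D_s$ be the image of $p_{\nu(s,i)}$. Define the potential and the tensions by
$$W(p)=\sum_s\sum_{i=0}^{m}\lambda_{s,i}|Z_{s,i+1}-Z_{s,i}|^2,\qquad\tau_{s,i}=\lambda_{s,i}(Z_{s,i+1}-Z_{s,i}). \tag{3.2}$$

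Let $V$ be the vector field $(-x,y)$ in the coordinates (2.5). It is tangent to the fibres and satisfies $\iota_V\Omega=-dZ$. To the $i$-th attachment of $s$ we assign the vector
$$v_{s,i}=(\bar\tau_{s,i}-\bar\tau_{s,i-1})\,V\in T_{p_{\nu(s,i)}}X.$$
Since $g(\kappa v,\cdot)=\operatorname{Re}\Omega(v,\cdot)$, we have
$$\sum_{\nu(s,i)=\nu}\kappa_sv_{s,i}=\tfrac12\nabla_{p_\nu}W. \tag{3.3}$$
So the vectors at each core are balanced at a critical point of $W$.

A configuration together with a position $p^0$ is *admissible* if the following hold at $p^0$.

1. The incidence graph of cores and strings is connected, and strings attached to the same core have distinct $I_s$.
2. The polygonal path $Z_{s,0},\dots,Z_{s,m+1}$ lies in $D_s$. Along it $q'\neq0$, and $q$ vanishes only at the initial and final points. Moreover $p_{\nu(s,i)}=\Psi(x,y,Z_{s,i})$ with $0<|x|,|y|<1$.
3. The point $p^0$ is a non-degenerate critical point of $W$.
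4. All $v_{s,i}$ are non-zero, and the flat model of each core is an immersion.

Fix an admissible configuration. For $b$ near one of the paths, $q$ is invertible near $b$. So $(x,y)$ can be used as local coordinates on a neighbourhood of fixed size of $N_{q(b)}\subset\mathbb C^2$. We pull back $g,\kappa,\Omega$ and $Z$ to these neighbourhoods, where they are uniformly bounded with all derivatives.

Write $P_{s,i}(p)\in\mathbb C^2$ for the coordinates of $p_{\nu(s,i)}$. Using a local quaternionic frame, identify $T_{p_\nu}X$ with a fixed $\mathbb R^4$. The differential of the chart at $P_{s,i}(p)$ identifies it also with $\mathbb C^2$.

### 3.3. Construction of the initial surface

Let $\varepsilon>0$ be small, and choose integers $n_{s,i}$ with
$$\Big|n_{s,i}-\frac{\pi}{\varepsilon A_s\lambda_{s,i}}\Big|\leq2\varepsilon^{-1/2}. \tag{3.4}$$
We drop the index $s$ when discussing a single string. Put $n=\sum_in_i$ and $k_i=n_0+\dots+n_{i-1}$, so that $k_0=0$ and $k_{m+1}=n$. Put $\varepsilon_k=\varepsilon\min(k,n-k)$. Let $b_0^0,\dots,b_n^0$ interpolate linearly between the values $b^0_{k_i}=Z_i(p^0)$.

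The construction depends on a finite list $\Theta$ of independent parameters. These are the position $p$ and, for each string, points $P_1,\dots,P_m\in\mathbb C^2$, numbers $\tau_0,\dots,\tau_m\in\mathbb C$, and points $b_k\in D$ for $k\notin\{k_0,\dots,k_{m+1}\}$. They range over the product of closed balls
$$\mathcal B:\quad|p-p^0|\leq r_0,\quad|P_i-P_i(p^0)|\leq r_0,\quad|\tau_i-\tau_i(p^0)|\leq r_0,\quad|b_k-b_k^0|\leq r_0\varepsilon_k.$$
The radius $r_0$ is small and independent of $\varepsilon$. In particular, $p^0$ is the only critical point of $W$ in its ball. All estimates below are uniform on $\mathcal B$ and in the choice (3.4).

Let $b_0,b_n$ be the anchors, let $b_{k_i}=Z(P_i)$ for $1\leq i\leq m$, and put $t_k=q(b_k)$. By condition (2),
$$C^{-1}\varepsilon_k\leq|t_k|\leq C\varepsilon_k. \tag{3.5}$$

**Strings.** A string is made of $n+1$ pieces. Piece $0$ is the disc $\{(0,w):|w|\le1\}$, piece $n$ is the disc $\{(z,0):|z|\le1\}$, and piece $k$ is the annulus $N_{t_k}$ for $0<k<n$. Glue the circle $|w_k|=1$ to the circle $|z_{k+1}|=1$ by $z_{k+1}w_k=1$. The result is a Riemann sphere, with marked points $P_i$ in the pieces $k_i$. The initial map is $(x,y)=(z,w)$ on each piece.

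Let $\zeta_i$ be the coordinate on this sphere that equals $0$ and $\infty$ at the centres of the first and last pieces, and $1$ at $P_i$. The Gauss lift on the string will be the meromorphic function
$$h=\varepsilon\bar\tau_0+\sum_{i=1}^mc_i\frac{\zeta_i}{\zeta_i-1},\qquad c_i=\varepsilon(\bar\tau_i-\bar\tau_{i-1}). \tag{3.6}$$
By condition (4), $|c_i|$ is comparable to $\varepsilon$. Write $\tau_{(k)}=\tau_i$ for $k_i\leq k<k_{i+1}$, and $\tau_{(n)}=\tau_m$. Since $w_{k+1}=t_{k+1}w_k$, on every unmarked piece $k$ we have
$$|h-\varepsilon\bar\tau_{(k)}|\leq C\varepsilon\sum_{i=1}^m\delta_0^{|k-k_i|}. \tag{3.7}$$

On a disc of fixed size about $P_i$, the function $\sigma=c_i/h=(\zeta_i-1)(1+O(\zeta_i-1))$ is a coordinate. In it the initial map is $P_i+\sigma V(P_i)+O(|\sigma|^2)$. Outside these discs $h=O(\varepsilon)$.

**Cores.** Each core is a copy of $\mathbb S$, on which the initial map is the constant $p_\nu$. For each attachment, remove the *holes* $\{|\sigma|<|c_i|^{1/2}\}$ from the string and $\{|h_s|<|c_i|^{1/2}\}$ from the core. Then glue the boundaries by $h_s\sigma=c_i$.

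We obtain a closed connected Riemann surface $\Sigma$, whose genus is the first Betti number of the incidence graph. The identity on the cores and the functions $h_s=h$ on the strings fit together to a holomorphic map $a:\Sigma\to\mathbb S$. The strings are mapped into small discs, so $a$ has degree $d$.

## 4. Perturbation to minimal surfaces

We solve (2.1) for the map $a$ just constructed, in two stages. For each $\Theta$, a contraction argument solves it up to finitely many defects. A degree argument then finds a $\Theta$ for which the defects vanish.

The following estimates transfer a function across a neck. Let $F$ be defined on $\{|\sigma|\leq|c|^{1/2}\}$, and put $\hat F(h)=F(c/h)-F(0)$ for $|h|\geq|c|^{1/2}$. A change of variables and Morrey's inequality give
$$\|d\hat F\|_{L^4}\leq\|dF\|_{L^4},\qquad\big\||h|\,d\hat F\big\|_{L^4}=|c|^{1/2}\|dF\|_{L^4},\qquad|\hat F(h)|\leq C|c/h|^{1/2}\|dF\|_{L^4}. \tag{4.1}$$

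### 4.1. The linear problem on the building blocks

On a core, the unknowns are a function $\eta_\nu\in W^{1,4}(\mathbb S,\mathbb R^4)$ of mean zero and a vector $e_\nu\in\mathbb R^4$. Fix a right inverse $\iota$ of $\mathcal F$ with values in smooth $(0,1)$-forms. By Lemma 3.1, the map $(\eta,e)\mapsto\mathcal D\eta+\iota(e)$ is an isomorphism.

On the annulus $k$ of a string, the unknowns are $\mathbb C^2$-valued $W^{1,4}$ functions $\varphi_k,\psi_k$ on the unit disc, with $\varphi_k(0)=\psi_k(0)$. Put
$$\xi_k=\varphi_k(z)+\psi_k(w)-\varphi_k(0),\qquad U_k=(x_k,y_k)=(z,w)+\xi_k.$$
On the end discs we use $\xi_0=\psi_0(w)$ and $\xi_n=\varphi_n(z)$. Along the circle joining pieces $k$ and $k+1$ we impose
$$x_{k+1}y_k=1,\qquad x_{k+1}y_{k+1}-x_ky_k\ \text{ is constant},\qquad\oint\xi^1_{k+1}\,\frac{dz}{z^2}=0. \tag{4.2}$$
We also impose $\psi_0^2(0)=\varphi_n^1(0)=0$. Superscripts denote components. By (2.5), the two maps to $X$ agree along the circle if the constant in (4.2) is zero.

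We write these conditions as $B\xi=B'(\xi)$, with $B$ linear and $B'$ quadratic. The first two conditions in (4.2) take values in the Banach algebra $W^{3/4,4}(S^1)$ of traces and in its quotient by the constants. All spaces attached to a string carry the supremum over $k$ of the individual norms.

**Lemma 4.1.** *There is a universal $\delta_0>0$ such that, if all $|t_k|<\delta_0$, the operator*
$$(\varphi_k,\psi_k)_k\longmapsto\big((\bar\partial\varphi_k,\bar\partial\psi_k)_k,\ B\xi\big)$$
*is an isomorphism whose inverse is bounded independently of $n$ and of the $t_k$.*

*Proof.* By (4.1), the operator differs by $O(\delta_0^{1/2})$ in norm from the one with all $t_k=0$. So it suffices to treat that case. The Cauchy transform, normalised to vanish at the origin, reduces the problem to inverting $B$ on holomorphic $\varphi_k,\psi_k$.

With $w=1/z$, the components of $B$ at a junction are
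$$\varphi_{k+1}^1/z+\psi_k^2/w,\qquad z\varphi^2_{k+1}-w\psi^1_k\ \ \text{modulo constants},\qquad2\pi\mathrm i\,(\varphi^1_{k+1})'(0).$$
The positive and negative Fourier modes of the second component determine $\varphi^2_{k+1}$ and $\psi^1_k$. The conditions $\varphi_k(0)=\psi_k(0)$ and the two end conditions then determine all $\varphi_k^1(0)$ and $\psi_k^2(0)$. Finally, the first and third components determine the remaining Taylor coefficients of $\varphi^1_{k+1}$ and $\psi_k^2$.

Each step is uniquely solvable for arbitrary data and involves only neighbouring pieces. The Riesz projections and holomorphic extension are bounded on the trace space, which gives the uniform bound. ∎

### 4.2. The non-linear problem

We now assemble a map $u$ from the unknowns, initially allowing jumps across the gluing circles.

**On a string.** On piece $k$, let $u$ be given in coordinates by $U=U_k$. Near an attachment to the core $\nu$ we set instead
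$$U=U_k+\chi(\sigma)\,\hat\eta,\qquad\hat\eta(\sigma)=\eta_\nu(c/\sigma)-\eta_\nu(0).$$
Here $c=c_i$, and $\eta_\nu$ is written in the coordinate $h_s$. Define a $(0,1)$-form $R$ to be zero on the holes and, elsewhere,
$$R=-\bar h\,\kappa(U)\,\partial U-\bar\partial\chi\cdot\hat\eta+\chi\,\bar h\,\kappa(p_\nu)\,\partial\hat\eta.$$
The last two terms occur only near attachments. The string equations are
$$\bar\partial\varphi_k=\mathbf 1_{\{|z|>|t_k|^{1/2}\}}R,\qquad\bar\partial\psi_k=\mathbf 1_{\{|w|>|t_k|^{1/2}\}}R,\qquad B\xi=B'(\xi). \tag{4.3}$$
They imply $\bar\partial\xi_k=R$ on each piece.

**On a core.** Choose charts $\Phi_J:(\mathbb R^4,0)\to(X,p_\nu)$, smooth in $J\in\mathbb S$ and in $p_\nu$, with derivative the identity at $0$. For $J$ near $I_s$, require $\Phi_J$ to be the chart $(x,y)$ of the string $s$, translated by $P_{s,i}(p)$. On the complement $\mathbb S^\circ$ of the holes put $u(J)=\Phi_J(\Xi(J))$, where
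$$\Xi=\eta_\nu+\sum\chi(h_s)\,\hat U,\qquad\hat U(h_s)=U_{k_i}|_{\sigma=c/h_s}-U_{k_i}|_{\sigma=0}.$$
The sum runs over the attachments of this core.

Pull (2.1) back by $\Phi_J$ and take the $(0,1)$-part. For small $\Xi$ this gives an equivalent equation
$$\mathcal D\Xi+\mathcal Q(\Xi)=0,\qquad\mathcal Q(\Xi)=\mathcal Q_1(J,\Xi)\,d\Xi+\mathcal Q_0(J,\Xi),$$
with smooth coefficients. Let $\varrho$ be the distance in $\mathbb S$ to the set of attaching points $I_s$. Near $I_s$ the chart is $I_s$-holomorphic and independent of $J$. Hence
$$|\mathcal Q_1|\leq C\varrho|\Xi|,\qquad|\mathcal Q_0|\leq C\varrho|\Xi|^2, \tag{4.4}$$
with the corresponding bounds on the derivatives in $\Xi$. The core equation is
$$\mathcal D\eta_\nu+\iota(e_\nu)=-\mathbf 1_{\mathbb S^\circ}\big(G+\mathcal Q(\Xi)\big),\qquad G=\sum\big(d\chi\cdot\hat U+\chi\,\partial\hat U\big)^{0,1}, \tag{4.5}$$
where $\partial$ refers to $I_s$.

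Suppose that (4.3) and (4.5) hold and that all $e_\nu=0$. Then $U_k$ is holomorphic on the holes of the strings, so $G=\mathcal D\sum\chi\hat U$, and $u$ solves (2.1) on the cores. Also $\mathcal D\eta_\nu=0$ on the holes of the cores, so $\bar\partial\hat\eta=-\bar h\kappa(p_\nu)\partial\hat\eta$. By the definition of $R$, the map $u$ therefore solves (2.3) on the strings. On unmarked pieces this holds for any value of the $e_\nu$.

**Proposition 4.2.** *For small $\varepsilon$, the system (4.3), (4.5) has a solution of norm $O(\varepsilon^{3/4})$ that depends continuously on $\Theta\in\mathcal B$. If $\Xi^0$ denotes the value of $\Xi$ when all unknowns vanish, then*
$$\big\|\mathcal D\eta_\nu+\iota(e_\nu)+\mathbf 1_{\mathbb S^\circ}\mathcal D\Xi^0\big\|_{L^4}\leq C\varepsilon^{5/4},\qquad|\mathcal D\Xi^0|\leq C\varepsilon/\varrho. \tag{4.6}$$

*Proof.* The left-hand sides of (4.3) and (4.5) form a uniformly invertible linear operator. We estimate the right-hand sides on the ball of radius $\varepsilon^{1/2}$.

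Outside the holes, $|h|\leq C\varepsilon^{1/2}$ on the strings. Moreover $\|h\|_{L^4}\leq C\varepsilon^{3/4}$ on each piece, because $|h|=|c/\sigma|$ near an attachment. By (4.1), $dU$ is bounded in $L^4$, and $\hat\eta$ is bounded by $C\varepsilon^{1/2}\|\eta_\nu\|$ on the support of $d\chi$. So $R$ has norm $O(\varepsilon^{3/4})$ at the origin and Lipschitz constant $O(\varepsilon^{1/2})$. The term $B'$ vanishes at the origin and has Lipschitz constant $O(\varepsilon^{1/2})$.

The $(0,1)$-part of an $I_s$-linear form is at most $C|h_s|$ times its size. At the origin $G=\mathcal D\Xi^0$, and $|\Xi^0|+\varrho|d\Xi^0|\leq C\varepsilon/\varrho$. This gives the second bound in (4.6), and so $\|G\|_{L^4(\mathbb S^\circ)}\leq C\varepsilon^{3/4}$ at the origin. The map $G$ is affine in the unknowns, and by (4.1) its linear part has norm $O(\varepsilon^{1/2})$.

If the unknowns have norm $r\leq\varepsilon^{1/2}$, then on $\mathbb S^\circ$
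$$\|\Xi\|_{L^\infty}\leq C\varepsilon^{1/2},\qquad\|\varrho\,\Xi\|_{L^4}+\|\varrho\,d\Xi\|_{L^4}\leq C(\varepsilon^{3/4}+r).$$
By (4.4), $\|\mathcal Q\|_{L^4}\leq C\varepsilon^{1/2}(\varepsilon^{3/4}+r)$, and $\mathcal Q$ has Lipschitz constant $O(\varepsilon^{1/2})$.

The contraction principle now gives a solution with $r=O(\varepsilon^{3/4})$. Substituting this into the last estimates gives (4.6).

The Banach space does not depend on $\Theta$. For fixed unknowns, the value of the contraction is continuous in $\Theta$. The fixed point is therefore continuous in $\Theta$. ∎

### 4.3. The matching conditions

Three kinds of defect remain: the vectors $e_\nu$, the jumps at the attachments, and the constants in (4.2).

In the coordinates $(x,y)$, the jump of $u$ across an attaching circle is the constant
$$U_{k_i}(P_i)-P_i(p)-\eta_\nu(I_s)=P_i-P_i(p)+O(\varepsilon^{3/4}). \tag{4.7}$$
On the same circle, $\Xi^0=(c/h_s)V(P_i)+O(\varepsilon)$. Applying $\mathcal F$ to (4.6) and using (3.1), we get
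$$\varepsilon^{-1}e_\nu=-4\pi\sum_{\nu(s,i)=\nu}\kappa_s\big((\bar\tau_{s,i}-\bar\tau_{s,i-1})V(P_{s,i})\big)+O(\varepsilon^{1/4}). \tag{4.8}$$

The constants in (4.2) are measured by the fluxes
$$F_k^-=\frac1{2\pi\mathrm i}\oint_{|z|=1}Z\,\frac{dx_k}{x_k},\qquad F_k^+=\frac1{2\pi\mathrm i}\oint_{|w|=1}Z\,\frac{dy_k}{y_k},\qquad\mathcal J_k=F^-_{k+1}-F^+_k.$$
These are well defined and continuous in $\Theta$, because traces lie in $C^0\cap H^{1/2}$.

By (4.2), $\mathcal J_k$ is the constant at the $k$-th junction multiplied by the integral of a difference quotient of $Z(q)$ against $dy_k/(2\pi\mathrm iy_k)$. This factor equals $1/q'(b_k)+O(r_0)+o(1)$, which is non-zero. So the constant vanishes if and only if $\mathcal J_k=0$.

**Lemma 4.3.** *As $\varepsilon\to0$, uniformly in $k$,*
$$\begin{aligned}\sum_{l<k}\mathcal J_l&=b_k-b_0-\frac{\varepsilon A}{\pi}\sum_{0\le l<k}\tau_{(l)}+o(\varepsilon_k)&&(1\leq k\leq k_m),\\ \sum_{l\geq k}\mathcal J_l&=b_n-b_k-\frac{\varepsilon A}{\pi}\sum_{k\leq l<n}\tau_{(l)}+o(\varepsilon_k)&&(k_m\leq k<n).\end{aligned} \tag{4.9}$$

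*Proof.* Consider an unmarked annulus $k$, and write $t=t_k$. By (3.5), $\varepsilon^{3/4}=o(|t|^{1/2})$. Hence $x_k\neq0$ on the half $|z|\geq|w|$, and $y_k\ne0$ on the other half. On these halves $\Omega$ has the primitives $-Z\,dx/x$ and $Z\,dy/y$ respectively. Their difference $Z\,dq/q$ is exact along the middle circle, where $q=t(1+o(1))$.

Let $F_k^0$ be defined like $F_k^-$, but on the middle circle. By Stokes' theorem, $F_k^0-F_k^-$ and $F_k^+-F_k^0$ are the integrals of $u^*\Omega/2\pi\mathrm i$ over the two halves. The same holds on the end discs if we put $F_0^0=b_0$ and $F_n^0=b_n$. There one uses the holomorphic primitives $(Z-b_0)\,dy/y$ and $-(Z-b_n)\,dx/x$.

On $\{|t|^{1/2}\leq|z|\leq2|t|^{1/2}\}$ write $x_k=ze^H$. Then
$$\|dH\|_{L^2}=O(\varepsilon^{3/4}|t|^{-1/2})=o(1),\qquad\|Z-b_k\|_{L^\infty}+\|dZ\|_{L^2}=O(\varepsilon^{3/4}|t|^{1/2})=o(|t|).$$
The scale-invariant trace inequality $|\oint Z\,dH|\leq C\|dZ\|_{L^2}\|dH\|_{L^2}$ now gives $F_k^0=b_k+o(\varepsilon_k)$.

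On a marked piece we simply have $F_k^\pm=b_k+O(\varepsilon^{3/4})$. Marked pieces enter (4.9) only when $\varepsilon_k$ is bounded below, so this estimate suffices for them.

The initial map of an annulus covers a fibre once. On an unmarked annulus we therefore have $\int u^*\omega=A+O(\varepsilon^{3/4})$. By (2.4) and (3.7),
$$\frac1{2\pi\mathrm i}\int_{N_{t_l}}u^*\Omega=\frac{\varepsilon A}{\pi}\tau_{(l)}+O(\varepsilon^{7/4})+O\Big(\varepsilon\sum_i\delta_0^{|l-k_i|}\Big).$$

Sum these relations from the first disc to the middle circle of piece $k$. If $k\geq\varepsilon^{-1/2}$, then the first disc, the last half-annulus and the geometric series contribute $O(\varepsilon)=o(\varepsilon_k)$. If $k<\varepsilon^{-1/2}$, the geometric series is exponentially small and $t_k=o(1)$. In that case the first disc and the last half-annulus together have $\omega$-area $A+o(1)$, since in the limit they form the nodal fibre.

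This proves the first formula. The second follows by summing from the other end. ∎

**Theorem 4.4.** *For every admissible configuration there are classes $\beta_s\in\Lambda$ with the following property. For all small $\varepsilon$ and all integers satisfying (3.4), there is a minimal immersion $u:\Sigma\to X$ such that:*

1. *$\Sigma$ is closed and connected, and its genus is the first Betti number of the incidence graph;*
2. *the Gauss lift is the map $a$ of §3.3, of degree $d$;*
3. *the core $\nu$ is mapped within distance $o(1)$ of $p_\nu^0$, and the string $s$, with its holes filled near these points, represents $n_sf_s+\beta_s$, where $n_s=\sum_in_{s,i}$;*
4. *the area is comparable to $\varepsilon^{-1}$;*
5. *$u$ is unstable.*

*Proof. Existence.* The left-hand sides of (4.7), (4.8) and (4.9) define a continuous map $\mathcal E$ on $\mathcal B$. It has as many components as there are parameters: four real ones for each core, and $2m+n$ complex ones for each string. Write $\mathcal E=\mathcal E_0+\mathcal E_1$, where $\mathcal E_0$ consists of the explicit terms and $\mathcal E_1$ of the errors.

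Suppose $\mathcal E_0+t\mathcal E_1$ vanishes at some $\Theta\in\mathcal B$, with $t\in[0,1]$. Then we obtain, in order:

- $P_i=P_i(p)+o(1)$, from (4.7);
- $\tau_i=\lambda_i(Z_{i+1}(p)-Z_i(p))+o(1)$, from (4.9) at the indices $k_i$ and from (3.4);
- $\nabla W(p)=o(1)$, from (4.8) and (3.3), and hence $p=p^0+o(1)$;
- $b_k=b_k^0+o(\varepsilon_k)$, from (4.9).

So for small $\varepsilon$ the homotopy has no zero on $\partial\mathcal B$.

For $\mathcal E_0$, the equations (4.7) and (4.9) determine $P,\tau,b$ uniquely and non-degenerately in terms of $p$. The remaining equation says that $p$ is a critical point of the potential (3.2) with weights $\pi/(\varepsilon A_sn_{s,i})=\lambda_{s,i}+o(1)$. By admissibility condition (3), $\mathcal E_0$ therefore has exactly one zero in $\mathcal B$, and this zero is non-degenerate.

Hence $\mathcal E$ has Brouwer degree $\pm1$ and has a zero. At this zero all defects vanish, so $u$ is a continuous $W^{1,4}$ solution of (2.1) on $\Sigma$. It is smooth by elliptic regularity [MS, Appendix B], and it is weakly conformal and harmonic by §2.1.

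*Absence of branch points.* Take any sequence $\varepsilon\to0$ and a point on each surface. We show that, along a subsequence, suitable rescalings of $u$ about these points converge uniformly to an immersion. The rescaled equations converge smoothly to a linear elliptic equation, so interior estimates then give smooth convergence. This excludes branch points for small $\varepsilon$. There are three cases.

(a) *The points lie on a string, or on a core with $\varrho=O(\varepsilon^{1/2})$.* Rescale the domain and the target by $\varepsilon^{-1/2}$. The map differs from the initial map of the string by $O(\varepsilon^{3/4})$. Also $t_{k+1}-t_k=O(\varepsilon^{3/4})$, because the pieces match. By (3.5) the limit is an immersion into a plane or a smooth conic.

(b) *The points lie on a core and $\varrho$ is bounded below.* By (4.6) and dominated convergence, $\varepsilon^{-1}\mathcal D\eta_\nu$ converges to $-\mathcal D\sum\chi v_{s,i}/h_s$ in $L^{3/2}$, and locally in $L^4$ away from the $I_s$. So $\varepsilon^{-1}\eta_\nu$ converges in $W^{1,3/2}$, and $\varepsilon^{-1}\Xi$ converges locally uniformly to the flat model. This is an immersion by admissibility condition (4).

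(c) *The points lie on a core at $|h_s|=r$, where $r\to0$ and $r\varepsilon^{-1/2}\to\infty$.* Work on an annulus where $|h_s|$ is comparable to $r$. The interior estimate, the $W^{1,3/2}$ bound from (b), and (4.6) give
$$\operatorname{osc}\eta_\nu\leq C\big(r^{-1/3}\|d\eta_\nu\|_{L^{3/2}}+r^{1/2}\|\mathcal D\eta_\nu\|_{L^4}\big)\leq C\varepsilon r^{-1/3}=o(\varepsilon/r).$$
The function $\xi_{k_i}$ is holomorphic on the hole of the string. By the Schwarz lemma, $|\xi_{k_i}(\sigma)-\xi_{k_i}(0)|\leq C\varepsilon^{1/4}|\sigma|$ there. Thus $\hat U=(c/h_s)(V+o(1))$. After rescaling the domain by $1/r$ and the target by $r/\varepsilon$, the limit is the immersion $v_{s,i}/h$.

*Homology and area.* The cores have area $o(1)$ and converge to the points $p_\nu^0$. Each annulus has area $A_s+o(1)$, which proves (4).

A string is uniformly close to the following cycle. Take the initial maps of all its pieces, and join consecutive ones by the tubes $\Psi(\{|x|=1\})$ over the segments $[b_k,b_{k+1}]$. As a chain, each of the $n-1$ annuli is a whole fibre. The tubes and the two end discs form a cycle whose class depends only on the anchors, because $D_s$ is simply connected. This proves (3).

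*Instability.* Micallef [Mi] proved that a complete, oriented, parabolic, stable minimal surface in $\mathbb R^4$ is holomorphic for some orthogonal complex structure. The flat model is complete and parabolic. It is not holomorphic, because the logarithmic term in $C_v$ gives $d\Xi_\infty\circ j$ a non-zero period around each end.

The flat model therefore has a compactly supported variation with negative second variation of area. By the smooth convergence in (b), so does $u$ for small $\varepsilon$. ∎

## 5. Applications

We now choose configurations that realise a given topological type, and then record a consequence for Fueter maps.

### 5.1. Proof of the main theorem

The necessity of the condition on $(\gamma,d)$ was explained in the introduction. Suppose that it holds. Then there is a connected graph with $d$ vertices and $\gamma+d-1$ edges, possibly with multiple edges, in which no edge joins a vertex to itself. Its vertices will be the cores.

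Fix any $M\geq22$. Proposition 2.3 gives $\delta$-good fibrations indexed by $0\leq j<M+\gamma+d$, where $\delta=\min(\delta_0,(M+\gamma+d)^{-1})$. We use the indices $j>M$ to label the edges of the graph. Let $T_j$ be the triangles, with vertices $B_{j,1},B_{j,2},B_{j,3}$.

**A common point.** By the choice of $\delta$, the preimages of the $T_j$ in $X$ have an intersection of positive volume. Choose a point $o$ in this intersection. Discarding a set of measure zero, we may assume the following for every $j$.

- The point $Z_j(o)$ is interior to $T_j$.
- The segments from $Z_j(o)$ to the three vertices contain no zero of $q_j'$, and no zero of $q_j$ other than the vertices.
- The point $o$ has coordinates $0<|x|,|y|<1$ for the $j$-th fibration.

We may also assume that two of the fibres through $o$ with $1\leq j\leq22$ are transverse at $o$. Indeed, some $f_i\cdot f_j$ is non-zero. The corresponding real-analytic map $X\to\mathbb P^1\times\mathbb P^1$ then has non-zero degree, so it is a local diffeomorphism almost everywhere.

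Let $\mu_{j,1},\mu_{j,2},\mu_{j,3}>0$ be the barycentric coordinates of $Z_j(o)$ in $T_j$.

**The strings.** To each core $\nu$ and each $j\leq M$ attach two strings:

| complex structure | anchors | weights |
|---|---|---|
| $I_j$ | $B_{j,1},\ B_{j,2}$ | $\theta_j\ell_{j,\nu},\ \ \theta_j\mu_{j,2}$ |
| $-I_j$ | $B_{j,1},\ B_{j,3}$ | $\theta_j(\mu_{j,1}-\ell_{j,\nu}),\ \ \theta_j\mu_{j,3}$ |

The second string uses the conjugate coordinates and has fibre class $-f_j$. Here $0<\ell_{j,\nu}<\mu_{j,1}$, while $\theta_0=1$ and $\theta_j=\theta>0$ for $j\geq1$. Together the two strings contribute
$$\theta_j|Z_j(p_\nu)-Z_j(o)|^2+\text{const}$$
to $W$, independently of $\ell_{j,\nu}$. By transversality, the sum of these terms has a non-degenerate minimum at $(o,\dots,o)$.

For each edge $j>M$, add one string for $I_j$, attached to the two ends of the edge. Give it both anchors at $B_{j,1}$ and all three weights equal to $\theta'>0$. The incidence graph is now connected and has first Betti number $\gamma$. For fixed $\theta$ and small $\theta'$, the potential has a non-degenerate critical point $p^0$, which tends to $(o,\dots,o)$ as $\theta'\to0$.

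**Admissibility.** Conditions (1)–(3) of §3.2 hold for small $\theta'$. The vectors $v_{s,i}$ of the paired strings are non-zero, because $Z_j(p^0_\nu)$ is not on the line through their anchors. Those of the edge strings are non-zero because the middle tension is much smaller than the other two.

It remains to make the flat models immersions. Take $\ell_{0,\nu}=\ell$ for all $\nu$. At $o$, the pair with $j=0$ has vectors $\pm v$, where
$$v=\overline{\ell\,(B_{0,1}-Z_0(o))+\mu_{0,2}(B_{0,2}-Z_0(o))}\;V.$$
Different values of $\ell$ give different real lines $\mathbb Rv$ in $\mathbb CV$. By §3.1 they give different tangent planes of $C_v$ at any fixed point of $\mathbb S\setminus\{\pm I_0\}$. So we can choose $\ell$ such that, at every $\pm I_j$ with $j\geq1$, the tangent plane of $C_v$ differs from the tangent plane at $o$ of the $j$-th fibre.

All other vectors $v_{s,i}$ are tangent to the corresponding fibres and have size $O(\theta+\theta')$. Choose $\theta$ small and then $\theta'$ small. Lemma 3.2 now gives condition (4). These choices are independent of the $\ell_{j,\nu}$ with $j\geq1$, which are still free.

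**The homology class.** Put $L_s=\frac{\pi}{A_s}\sum_i\lambda_{s,i}^{-1}$. The pair $(j,\nu)$ contributes
$$\frac{\pi}{A_j\theta_j}\Big(\frac1{\ell_{j,\nu}}-\frac1{\mu_{j,1}-\ell_{j,\nu}}+\frac1{\mu_{j,2}}-\frac1{\mu_{j,3}}\Big)f_j$$
to $\sum_sL_sf_s$. The coefficient takes every real value as $\ell_{j,\nu}$ varies. Since $f_1,\dots,f_{22}$ is a basis, we can choose $\ell_{1,1},\dots,\ell_{22,1}$ last, so that
$$\sum_sL_sf_s=0.$$

Start with $n_{s,i}=\lfloor\pi/(\varepsilon A_s\lambda_{s,i})\rfloor$. The class $\sum_s(n_sf_s+\beta_s)$ then stays bounded as $\varepsilon\to0$. By changing $n_{s,0}$ by bounded amounts for the strings of $I_1,\dots,I_{22}$ at the first core, we make this class equal to $\alpha$. Theorem 4.4 gives an unstable minimal immersion of genus $\gamma$, degree $d$ and class $\alpha$. It is not holomorphic because its Gauss lift is non-constant.

**Counting.** For each $1\leq j\leq M$, choose an integer $0\leq l_j\leq\varepsilon^{-1/2}$, and add it to $n_{s,0}$ for both strings of the pair $(j,1)$. This preserves (3.4) and the total class.

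The integers $l_j$ can be recovered from the immersion. Take the preimage under the Gauss lift of a fixed small disc about $I_j$, and close up its image inside a fixed small ball about $o$ containing the $p^0_\nu$. By Theorem 4.4(3), the class of the resulting cycle determines $l_j$.

For every small $\varepsilon$ we thus obtain at least $\varepsilon^{-M/2}$ immersions of area at most $C_M/\varepsilon$, distinct up to orientation-preserving reparametrisation. Since $M$ is arbitrary, the theorem follows. The corollary is the case $(\gamma,d)=(0,1)$, together with Theorem 4.4(4). ∎

*Remark 5.1.* The surfaces have infinitely many distinct images. At almost every point of the image all sheets have the same unoriented tangent plane, so the multiplicity is at most $2d$, whereas the areas are unbounded. The proof also shows that the surfaces can be made to meet any given open set, by taking $\delta$ smaller than its relative volume.

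### 5.2. Fueter maps and triholomorphic maps

Parametrise a minimal sphere with degree-1 Gauss lift by $\mathbb S$. Its radial extension is a Fueter map $\mathbb R^3\setminus\{0\}\to X$, and adding a variable gives a triholomorphic map on $\mathbb R^4$ that is singular along a line. These maps are stationary harmonic exactly when $\int u^*\omega_J=0$ for all $J\in\mathbb S$; see [FT, §5.4]. Their density at the singularity is a fixed multiple of the area of $u$. The main theorem therefore has the following consequence.

**Corollary 5.2.** *For every hyperkähler metric on $X$, every class in $\pi_2(X)$ is represented by the links of homogeneous Fueter maps of arbitrarily large density. In particular, there are stationary homogeneous Fueter and triholomorphic maps to $X$ with null-homotopic link and arbitrarily large density.*

For the Atiyah–Hitchin target, Esfahani [Es] excludes singularities in limits of smooth Fueter sections by showing that their links would be null-homotopic. Corollary 5.2 shows that this topological condition alone cannot exclude singularities for any K3 target.
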